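# Gaussian fluctuations of the Euclidean minimal matching in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the shortest perfect matching of $n$ uniform random points in $[0,1]^d$ is asymptotically normal for every $d\ge3$. We also prove that the rescaled variance converges, and we give rates for both statements.

## 1. Introduction

Let $\mathrm{MM}_n$ be the least total Euclidean length of a perfect matching of $n$ independent uniform points in $[0,1]^d$. For odd $n$, one optimally chosen point is left out.

**Previous results.** It is classical that $\mathrm{MM}_n/n^{1-1/d}$ converges to a constant; see [Y]. The central limit theorem is one of the open problems in Chatterjee's ICM survey [C1, §5].

Talagrand [T] studied concentration. Chatterjee [C2] proved lower bounds on the fluctuations for a class of sampling densities. Feng [F] proved variance bounds of the sharp order $n^{1-2/d}$.

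Su [Su] recently proved the central limit theorem for $d=2$, for both matching and the travelling salesman problem. That proof uses that the cost $R^{d-1}$ of cutting out a box of side $R$ is no larger than the fluctuation scale $R^{d/2}$. This fails for $d\ge3$.

Limit laws are also known for spanning trees [KL], the monomer–dimer ground state [KR], mean-field assignment [M] and quadratic transport on the torus [FM]. To my knowledge, neither a limit law for $\mathrm{MM}_n$ nor convergence of its rescaled variance was known in any dimension $d\ge3$.

Write $d_W$ for the Wasserstein-1 distance and $\mathcal N$ for a standard normal variable.

**Theorem 1.** *Let $d\ge3$. There are constants $\sigma,\alpha,C\in(0,\infty)$, depending only on $d$, such that for all $n\ge2$,*
$$
\big|n^{2/d-1}\operatorname{Var}\mathrm{MM}_n-\sigma^2\big|\le \frac{C}{(\log n)^{\alpha}},
\qquad
d_W\!\left(\frac{\mathrm{MM}_n-E\,\mathrm{MM}_n}{\sqrt{\operatorname{Var}\mathrm{MM}_n}},\ \mathcal N\right)\le \frac{C}{(\log n)^{\alpha}}.
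$$
*The same holds, with another positive $\sigma$, for a Poisson$(n)$ number of points.*

Together with [Su], this settles the problem for uniform points in every dimension $d\ge2$. The rate is not claimed to be sharp.

**Method.** We use Goldstein's scheme for hierarchical structures [G], which builds on Wehr and Woo [WW]. A nonlinear quantity is written as a sum of independent copies at a smaller scale, plus a remainder. The sum contracts the distance between a law and its zero-bias transform, so a bound on the remainder gives a rate of normal approximation.

In [G] the remainder is bounded by Taylor expansion of a smooth combining function. Here no such function exists. Instead we study the alternating paths along which the global optimum and the block optima disagree.

- Two different paths rarely come close (§3). Matching duality bounds the alternating length between close encounters, and Hilbert's inequality shows that such bounds cannot hold often.
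- A single path has little effect on the averaged gradient of the remainder (§4).
- A parity identity converts this gradient bound into a variance bound (§5).

Superimposing two optimizers is an idea of Newman and Stein [NS], used for monomer–dimer systems in [KR]. The perturbation in §4 is in the spirit of [AW, DHP]. Parity arguments for matching also appear in [F, Su]. The block cost is the boundary functional of Redmond and Yukich; see [Y].

## 2. Set-up

Constants $C,c>0$ depend only on $d$, and we may assume that $n$ is large. Put $L=n^{1/d}$ and $Q=[0,L]^d$. Let $\Pi_t$ be a Poisson process of intensity $t$ on $Q$, and put $\Pi=\Pi_1$. Let $\mathcal X_j$ consist of $j$ independent uniform points of $Q$. Configurations are finite multisets, added with $+$. We write $\mathbb B(x,r)$ for an open ball and $\operatorname{sd}$ for standard deviation.

We use five standard facts.

**(F1)** For $m\ge2$, any $j$ points in an $m$-dimensional cube of side $s$ lie on a path of length at most $C_m s j^{1-1/m}$ [Y].

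**(F2)** A multigraph with straight edges is at least as long as a minimal perfect matching of its odd-degree vertices. Indeed, it contains edge-disjoint paths pairing those vertices.

**(F3)** Let $V$ be a point set of even size. There are weights $w_K\ge0$, indexed by the subsets $K\subset V$ of odd size, whose sum is the minimal perfect matching length of $V$, and such that
$$\sum_{K\text{ separating }x\text{ from }y}w_K\le|x-y|\qquad(x,y\in V).$$
This is the Edmonds–Johnson duality for $T$-joins [EJ] with $T=V$, combined with (F2).

**(F4)** Mecke's formula [LP]: $E\sum_{x\in\Pi_t}g(x,\Pi_t)=t\int_Q Eg(x,\Pi_t+x)\,dx$.

**(F5)** Hilbert's inequality [HLP]: $\big|\sum_{s\ne t}a_sb_t/(t-s)\big|\le\pi\|a\|_2\|b\|_2$ for real sequences indexed by integers.

### The decomposition

Let $\Gamma\subset Q$ be closed and nonempty. A *$\Gamma$-matching* partitions a configuration into pairs and singletons. A pair costs its length, and a singleton costs its distance to $\Gamma$. Let $m_\Gamma$ be the minimal cost. Then
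$$
|m_\Gamma(\omega+x+y)-m_\Gamma(\omega)|\le|x-y|,\qquad
|m_\Gamma(\omega+x)-m_\Gamma(\omega)|\le\operatorname{dist}(x,\Gamma).\tag{1}
$$
In one direction, add the new pair or singleton. In the other, delete the new points and pair their former partners, or make a lone former partner a singleton. The triangle inequality bounds the extra cost.

Put $F=m_{\{0\}}$. This is the minimal perfect matching length, with the corner $0$ added when the number of points is odd. Under the obvious scaling,
$$|F(\mathcal X_n)-L\cdot\mathrm{MM}_n|\le\sqrt d\,L\le Cn^{1/3}.\tag{2}$$

Call $\ell$ *admissible* if $L/\ell$ is an integer and $L^{1/(40d)}\le\ell\le L^{1/(10d)}$. Divide $Q$ into *blocks* of side $\ell$. From now on $\Gamma$ is the union of their boundaries. Put
$$S=m_\Gamma,\qquad Z=F-S.$$
Since $0\in\Gamma$, we have $S\le F$. A pair joining two blocks can be replaced by two singletons at no extra cost. Hence $S(\omega)=\sum_b m_{\partial b}(\omega\cap b)$, summed over blocks $b$. In particular, $S(\Pi)$ is a sum of i.i.d. terms.

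Our main estimate concerns the remainder.

**Theorem 2.** *There is $\alpha=\alpha(d)>0$ such that, for every admissible $\ell$,*
$$\operatorname{sd}Z(\Pi)+\operatorname{sd}Z(\mathcal X_n)\le C\sqrt n\,(\log n)^{-\alpha}.$$

For both $F$ and $S$, distinct matchings have distinct costs at Lebesgue-almost every configuration. To see this, vary a point $x$ that the two matchings treat differently. Up to sign and a constant, the cost difference is $|x-p|-|x-q|$ with $p\neq q$, or $|x-p|$ minus a piecewise affine function. Such functions have null level sets.

So the optimizers are almost surely unique, also for every subconfiguration. The gradients $\nabla_xF$ and $\nabla_xS$ with respect to a point $x$ exist almost surely and have norm at most 1. If $x$ has partner $p$, the gradient is $(x-p)/|x-p|$.

## 3. Different disagreement paths rarely come close

Write $\Pi=\{X_1,\dots,X_N\}$, with $N$ Poisson$(n)$ and the $X_i$ independent and uniform. Let $M$ and $M'$ be the optimizers for $F$ and $S$. The matching $M$ has at most one singleton.

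Let $U$ be the set of singletons of $M'$. Then
$$E|U|\le Cn/\ell.\tag{3}$$
Indeed, optimality makes the balls $\mathbb B(x,\operatorname{dist}(x,\Gamma))$, $x\in U$, disjoint. Those of radius in $[2^j,2^{j+1})$ lie in a set of volume at most $C2^jn/\ell$, so there are at most $C2^{j(1-d)}n/\ell$ of them. Sum over $j\ge0$ and add the expected number of points within distance 1 of $\Gamma$.

Discard the pairs common to $M$ and $M'$, together with their points. The remaining points and pairs form a graph of maximum degree two. It has no cycle, since switching along a cycle would change the costs of $M$ and $M'$ by opposite nonzero amounts.

Call the components of this graph *paths*, allowing one-point paths. Every end of a path is a singleton of $M$ or $M'$, so there are at most $|U|+1$ paths. For $x,y$ on one path, let $[x,y]$ be the arc between them, and define its alternating length
$$A(x,y)=\sum_{e\in[x,y]\cap M'}|e|-\sum_{e\in[x,y]\cap M}|e|.$$

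Choose $R$ between $(\log n)^{1/(9d^2)}$ and twice that number, with $L/R$ an integer. Divide $Q$ into *cells* of side $R$, which need not be aligned with the blocks. Put $h=\lceil\ell^{1/2}\rceil$.

- A point of a path is *deep* if it is at least $h$ steps from both ends, and *shallow* otherwise.
- A deep point is *marked* if its cell contains a deep point of another path.
- A cell is *bad* if it contains a shallow or a marked point.

Thus, in a cell that is not bad, all path points are deep and lie on one path.

**Proposition 3.** $\sum_BP(B\text{ is bad})\le CnR^{-d-1}$, *where the sum is over the $nR^{-d}$ cells.*

We first bound alternating lengths by duality.

**Lemma 4.** *There are numbers $\operatorname{err}(e)\ge0$ on the path edges, with sum at most*
$$\mathcal E:=CL\Big[(|U|+1)^{1-1/d}+\big((N+1)/h\big)^{1-1/d}\Big],$$
*such that any two marked points $x,y$ on the same path satisfy*
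$$|A(x,y)|\le2\sqrt d\,R+\sum_{e\in[x,y]}\operatorname{err}(e).$$

*Proof.* Let $V$ be $\Pi$, with $0$ added if $N$ is odd. Regard $M$ as a perfect matching of $V$. Use (F1) to extend the pairs of $M'$ to a perfect matching $\widetilde M$ of $V$. Since $S\le F$, its length is $F+\Delta$ with
$$0\le\Delta\le CL(|U|+1)^{1-1/d}.$$

Take weights $w_K$ from (F3). Say that an edge *crosses* $K$ if exactly one of its ends lies in $K$. Each perfect matching crosses each odd set an odd number of times. Call $K$ *plain* if $M$ and $\widetilde M$ each cross it exactly once. Every other odd set has at least four crossings in total. The weighted number of crossings is at most $2F+\Delta$, while $\sum w_K=F$. Hence the sets that are not plain have total weight at most $\Delta/2$.

Call $K$ *large* if both $K$ and $V\setminus K$ have at least $h$ points. Select each point of $V$ independently with probability $1/h$, and join the selected points by a short path using (F1). This path crosses any given large $K$ with probability at least $(1-e^{-1})^2$. Taking expectations over the selection and using (F3) gives
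$$\sum_{K\text{ large}}w_K\le CL(|V|/h)^{1-1/d}.$$

Let $\mathcal K$ be the family of plain sets that are not large. Define
$$\operatorname{err}(e)=|e|-\sum_{K\in\mathcal K:\ e\text{ crosses }K}w_K\ \ge0.$$
Then
$$\sum_{e\in M}\operatorname{err}(e)+\sum_{e\in\widetilde M}\operatorname{err}(e)=2F+\Delta-2\sum_{K\in\mathcal K}w_K\le\mathcal E.$$

Substitute this decomposition of $|e|$ into $A(x,y)$. A set $K\in\mathcal K$ is crossed by at most one edge of $M$ and at most one of $M'$. If $K$ does not separate $x$ from $y$, the arc crosses it either not at all or once with each sign, so $K$ contributes zero. Otherwise it contributes $\pm w_K$.

Let $x'$ and $y'$ be deep points of other paths, lying in the cells of $x$ and $y$ respectively. Suppose $K\in\mathcal K$ separates $x$ from $y$, but separates neither $x$ from $x'$ nor $y$ from $y'$. The arc $[x,y]$ uses one crossing, so the path of $x'$ crosses $K$ at most once. One of the two arcs from $x'$ to an end of its path therefore stays on the side of $x$. That side has at least $h$ points. Likewise the side of $y$ has at least $h$ points. So $K$ is large, a contradiction.

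By (F3), the contributing sets therefore have total weight at most $|x-x'|+|y-y'|\le2\sqrt d\,R$. ∎

By (3) and Jensen's inequality, $E\mathcal E\le Cn\ell^{-1/3}$.

*Proof of Proposition 3.* Let $\mathcal G$ be generated by $N$, the cell of each $X_i$, and $M,M'$ viewed as partitions of the labels. This σ-field is generated by a countable partition. It determines the paths and marks, as sets of labels.

For a label $i$ interior to a path, let $p(i)$ and $q(i)$ be its partners in $M$ and $M'$. Put
$$a_i=|X_i-X_{q(i)}|-|X_i-X_{p(i)}|,\qquad \xi_i=a_i-E\big[a_i\mid\mathcal G,(X_j)_{j\ne i}\big].$$
The conditioning confines $X_i$ to one cell, so $|\xi_i|\le CR$. We show that $\xi_i$ is usually small at marked points, and then that it is rarely small at all.

*Step 1: $\xi_i$ is small at most marked points.* Put $J=\lceil\ell^{1/4}\rceil$. Orient each path by a rule that depends only on labels. Split its marked points into consecutive runs of $J$, with fewer than $J$ left over.

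For a run $z_1,\dots,z_J$, put $u_t=A(z_1,z_t)$. Let $s\ge2$. If $t<s$, then $u_t$ does not involve the position of $z_s$. If $t>s$, then $u_t-a_{z_s}$ does not involve it. Therefore, for $t\ne s$,
$$E[\xi_{z_s}u_t\mid\mathcal G]=\mathbf 1_{t>s}\,E[\xi_{z_s}^2\mid\mathcal G].$$
By (F5),
$$
\sum_{s=2}^JE[\xi_{z_s}^2\mid\mathcal G]\sum_{t=s+1}^J\frac1{t-s}
=E\Big[\sum_{s\ge2,\ t\ne s}\frac{\xi_{z_s}u_t}{t-s}\ \Big|\ \mathcal G\Big]
\le CRJ\,E\big[\max_t|u_t|\ \big|\ \mathcal G\big].
$$

Call $z_s$ *usable* if $2\le s\le J-\sqrt J$. For such $s$ the harmonic sum is at least $\frac12\log J\ge c\log n$. There are at most $N/J$ runs, and their arcs are edge-disjoint. Summing over runs and using Lemma 4,
$$
E\sum_{i\text{ usable}}\xi_i^2\le\frac{CRJ}{\log n}\Big(\frac{Rn}J+E\mathcal E\Big)\le\frac{CR^2n}{\log n}.\tag{4}
$$
The number of points that are shallow, or marked but not usable, is at most $(2h+J)(|U|+1)+CN/\sqrt J$. Its expectation is at most $Cn\ell^{-1/8}$.

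*Step 2: $\xi_i$ is rarely small.* Let $r\ge R$ and $\delta>0$. For distinct $p,q\in\mathbb R^d$ and any real $a$,
$$
\operatorname{Leb}\Big\{x:\ |x-p|,|x-q|\le r,\ \big||x-q|-|x-p|-a\big|\le\delta\Big\}\le\frac{Cr^d\delta}{|p-q|}.\tag{5}
$$
To prove this, use polar coordinates about $p$. With $s=|x-p|$ and $b=|p-q|$, we have $|x-q|^2=s^2+b^2-2sb\cos\theta$. For fixed $s$, the constraints confine $\cos\theta$ to an interval of length $2r\delta/(sb)$. For $d\ge3$, $\cos\theta$ has a bounded density under the uniform measure on the sphere. Integrating against $s^{d-1}ds$ gives (5).

Now fix $N$, $i$ and $(X_j)_{j\ne i}$. Once $p(i)$ is specified, the rest of $M$ is the unique optimizer on the points other than $i$ and $p(i)$. The same holds for $q(i)$ and $M'$. So the conditional expectation in the definition of $\xi_i$ depends on $X_i$ only through the cell of $X_i$ and the two labels $p(i),q(i)$.

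Take a union bound over these three choices and apply (5). Then sum over $i$, using $E[N(N-1)(N-2)]=n^3$. With $B^r$ the $r$-neighbourhood of a cell $B$, the expected number of interior points that have both partners within distance $r$ and $|\xi_i|\le\delta$ is at most
$$\sum_B\iint_{B^r\times B^r}\frac{Cr^d\delta}{|p-q|}\,dp\,dq\le Cnr^{3d-1}\delta.$$
At most $4F/r$ points have a partner farther away than $r$, and $EF\le Cn$ by (F1).

*Step 3: conclusion.* Apply Markov's inequality to (4) and combine the bounds. The expected number of shallow or marked points is at most
$$Cn\Big(\ell^{-1/8}+r^{-1}+r^{3d-1}\delta+\frac{R^2}{\delta^2\log n}\Big).$$
Take $r=R^{d+1}$ and $\delta=r^{-3d}$. Since $6d^2+7d+3\le9d^2$ and $R^{9d^2}\le C\log n$, every term in parentheses is at most $CR^{-d-1}$. ∎

## 4. A single path has little effect

Put $\tau=R^{-1/(32d^2)}$. Write $\Pi=\zeta+\eta$, where $\zeta$ and $\eta$ are independent Poisson processes of intensities $1-\tau$ and $\tau$.

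**Lemma 5.** *Let $B$ be a cell and $\Lambda\ge1$. Let $v$ be a smooth vector field on $\mathbb R^d$ that depends measurably on $\zeta$, vanishes outside $B$, is $\Lambda$-Lipschitz, and satisfies $|v|\le1$. Then*
$$E\sum_{x\in\eta}v(x)\cdot\nabla_xZ(\Pi)\le CR^d\Big(\Lambda R^{-1/4}+P(B\text{ is bad})^{1/2}\Big).$$

*Proof.* Put $s=\Lambda^{-1}R^{-d/2-1/4}$ and $\Phi(x)=x+sv(x)$. This is a diffeomorphism that is the identity outside $B$. Define
$$G(\eta)=\sum_{x\in\eta}v(x)\cdot\nabla_xF(\zeta+\eta),\qquad G'(\eta)=\sum_{x\in\eta}v(x)\cdot\nabla_xS(\zeta+\eta).$$
Both are bounded in absolute value by $N_B=|\eta\cap B|$, and $\|N_B\|_2\le CR^d$. We must bound $E[G-G']$.

Let
$$\Xi=\sum_{x\in\eta\cap B}\operatorname{dist}\big(x,(\Pi\setminus\{x\})\cup\{0\}\big)^{-1}.$$
By (F4) and the bound $P(\operatorname{dist}(x,\Pi)\le u)\le Cu^d$, we have $E\Xi\le CR^d$.

We use two elementary inequalities, valid when the vectors $e$ and $e+w$ are nonzero:
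$$
\frac{e+w}{|e+w|}\cdot w-\frac{2|w|^2}{|e|}\ \le\ |e+w|-|e|\ \le\ \frac e{|e|}\cdot w+\frac{|w|^2}{2|e|}.\tag{6}
$$
The left one holds because the two unit vectors differ by at most $2|w|/|e|$. The right one is concavity of the square root.

Take the optimal matching of $\zeta+\Phi\eta$ and move its points back. The left inequality in (6), together with $|v(\Phi x)-v(x)|\le\Lambda s$, gives
$$sG(\Phi\eta)\le F(\zeta+\Phi\eta)-F(\Pi)+Cs^2(\Xi+\Lambda N_B).\tag{7}$$

We claim that also
$$F(\zeta+\Phi\eta)-F(\Pi)\le sG'(\eta)+CR+Cs^2\Xi+2sN_B\mathbf 1_{\{B\text{ bad}\}}.\tag{8}$$
If $B$ is bad, this holds because $F$ is 1-Lipschitz in each point. If $B$ contains no path point, then $G=G'$, and we apply (6) to $M$.

In the remaining case, all path points in $B$ are deep and lie on one path. Let $x$ and $y$ be the first and last of them. Take the symmetric difference of the pairs of $M'$ with $[x,y]$, and add an edge $xy$ (no edge if $x=y$). This preserves all degree parities. By (F2) and the optimality of $M'$,
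$$A(x,y)\le|x-y|.$$
The same operation on $M$ gives a multigraph with all degrees odd, of length
$$F(\Pi)+A(x,y)+|x-y|\le F(\Pi)+CR.$$
In this multigraph, every point of $B$ other than $x,y$ is incident only to its $M'$-edge, and $x,y$ have degree at most three. Move the points of $\eta$ by $\Phi$. The right inequality in (6) shows that the length grows by at most $sG'+Cs+Cs^2\Xi$. Now (F2) gives (8).

Given $\zeta$, the process $\Phi\eta$ is Poisson with intensity $\tau\theta$, where $|\theta-1|\le Cs\Lambda\mathbf 1_B$. Its likelihood ratio $\rho$ with respect to $\eta$ satisfies
$$E[(\rho-1)^2\mid\zeta]=\exp\Big(\tau\int(\theta-1)^2\Big)-1\le CR^{-1/2}.$$
By Cauchy–Schwarz, $|EG(\Phi\eta)-EG(\eta)|\le CR^{d-1/4}$. Combining this with (7) and (8),
$$E[G-G']\le CR^{d-1/4}+CR/s+Cs\Lambda R^d+CR^dP(B\text{ is bad})^{1/2}.$$
Finally, $s\Lambda R^d\le R^{d-1/4}$, and $R/s=\Lambda R^{d/2+5/4}\le\Lambda R^{d-1/4}$ because $d\ge3$. ∎

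For a function $f$ of configurations, write $f_t(\omega)=Ef(\omega+\Pi_t)$. Put $H=Z_\tau$.

**Corollary 6.** *For every $w\in\mathbb R^d$,*
$$E\int_{Q\cap(Q-w)}|H(\zeta+x+w)-H(\zeta+x)|\,dx\le Cn(1+|w|)^2\tau^{-1}R^{-1/8},$$
*where $\zeta+x+w$ means $\zeta$ with the single point $x+w$ added.*

*Proof.* The function $g(x)=H(\zeta+x)$ is 2-Lipschitz. By (F4), the left side of Lemma 5 equals $\tau E\int v\cdot\nabla g$.

Put $\kappa=R^{-1/8}$. Let $\phi$ be a smooth symmetric probability density supported in $\mathbb B(0,\kappa)$, with $\|\nabla\phi\|_1\le C/\kappa$. Let $B^\circ$ consist of the points of $B$ farther than $\kappa$ from $\partial B$. On $B^\circ$ put $\bar g=\phi*g$, and choose
$$v=\phi*\big(\mathbf 1_{B^\circ}\nabla\bar g/|\nabla\bar g|\big),\qquad 0/0:=0.$$
Then $\int v\cdot\nabla g=\int_{B^\circ}|\nabla\bar g|$, and Lemma 5 applies with $\Lambda=C/\kappa$.

By Proposition 3, the average of $P(B\text{ is bad})^{1/2}$ over the cells is at most $CR^{-1/2}$. Hence
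$$E\sum_B\int_{B^\circ}|\nabla\bar g|\le Cn\tau^{-1}R^{-1/8}.$$

If $x$ and $x+w$ lie in the same $B^\circ$, then
$$|g(x+w)-g(x)|\le4\kappa+|w|\int_0^1|\nabla\bar g(x+uw)|\,du.$$
The other $x$ form a set of volume at most $Cn(1+|w|)/R$, and on that set the difference is at most $2|w|$. Integrate these bounds. ∎

## 5. Proof of Theorem 2

Corollary 6 controls the effect of moving a point. To bound a variance, we must control the effect of adding one.

Let $\mathcal L$ be the class of measurable functions $f$ of configurations in $Q$ such that
$$|f(\omega+x+y)-f(\omega)|\le2|x-y|,\qquad|f(\omega+x)-f(\omega)|\le2\sqrt d\,L.$$
Here, as in (1), $\omega+x+y$ has two added points. By (1), $Z\in\mathcal L$. The class is closed under $f\mapsto f(\omega+\cdot)$ and $f\mapsto f_t$.

Adding two copies of $x$ does not change $f\in\mathcal L$. It follows that $|f(\omega+x)-f(\omega+y)|\le2|x-y|$. Put $D_xf(\omega)=f(\omega+x)-f(\omega)$ and
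$$
\begin{aligned}
\Theta_{x,y}f(\omega)&=D_xf(\omega)+D_xf(\omega+y)\\
&=[f(\omega+x)-f(\omega+y)]+[f(\omega+x+y)-f(\omega)].
\end{aligned}\tag{9}
$$
Then $|\Theta_{x,y}f|\le4|x-y|$.

**Lemma 7.** *For $f\in\mathcal L$ and $t>0$,*
$$|D_xf_t(\omega)|\le CLe^{-2tn}+t\int_Qe^{-ct|x-y|^d}\,E|\Theta_{x,y}f(\omega+\Pi_t)|\,dy.\tag{10}$$
*In particular, $|D_xf_t|\le Ct^{-1/d}$.*

*Proof.* Let $\mu(r)$ be the volume of $Q\cap\mathbb B(x,r)$. For $r\le\sqrt dL$ we have $\mu(r)\ge cr^d$. Put $\Pi^r=\Pi_t\setminus\mathbb B(x,r)$ and $\psi(r)=ED_xf(\omega+\Pi^r)$.

Delete the points of $\Pi_t$ in order of distance from $x$ and apply (F4). This shows that $\psi$ is absolutely continuous and that, for almost every $r$,
$$
\begin{aligned}
\psi'(r)&=t\int_{Q\cap\partial\mathbb B(x,r)}E\big[D_xf(\omega+\Pi^r)-D_xf(\omega+\Pi^r+y)\big]\,dy\\
&=2t\mu'(r)\psi(r)-t\int_{Q\cap\partial\mathbb B(x,r)}E\,\Theta_{x,y}f(\omega+\Pi^r)\,dy.
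\end{aligned}
$$
These are surface integrals. Multiply by $e^{-2t\mu(r)}$ and integrate up to $r=\sqrt dL$:
$$D_xf_t(\omega)=e^{-2tn}D_xf(\omega)+t\int_Qe^{-2t\mu(|x-y|)}\,E\,\Theta_{x,y}f(\omega+\Pi^{|x-y|})\,dy.$$

The ball $\mathbb B(x,r)$ contains no point of $\Pi_t$ with probability $e^{-t\mu(r)}$, independently of $\Pi^r$. Therefore
$$e^{-t\mu(r)}E|\Theta_{x,y}f(\omega+\Pi^r)|\le E|\Theta_{x,y}f(\omega+\Pi_t)|.$$
This proves (10). The last claim follows from $|\Theta_{x,y}f|\le4|x-y|$ and $L=t^{-1/d}(tn)^{1/d}$. ∎

We also use the standard variance identity
$$\operatorname{Var}f(\Pi_u)=\int_0^u\!\int_QE\big(D_xf_t(\Pi_{u-t})\big)^2\,dx\,dt.\tag{11}$$
To obtain it, differentiate $t\mapsto E f_t(\Pi_{u-t})^2$, using $\frac d{dt}Eg(\Pi_t)=\int_Q ED_xg(\Pi_t)\,dx$ and $D_x(g^2)-2gD_xg=(D_xg)^2$. Differentiation is justified because $f\in\mathcal L$ grows at most linearly in the number of points. By Lemma 7 and $d\ge3$,
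$$\operatorname{Var}f(\Pi_u)\le Cn\,u^{1-2/d}\qquad(f\in\mathcal L).\tag{12}$$

### The Poisson case

Put
$$I=\int_QE|D_xZ_{2\tau}(\Pi_{1-2\tau})|\,dx.$$
For $t\ge2\tau$, Jensen's inequality gives $\int_QE|D_xZ_t(\Pi_{1-t})|\,dx\le I$. Splitting (11) at $t=2\tau$ and using Lemma 7,
$$\operatorname{Var}Z(\Pi)\le Cn\tau^{1-2/d}+C\tau^{-1/d}I.\tag{13}$$
We show that $I\le Cn\tau$.

Apply (10) with $f=H$ and $t=\tau$. The first term and the region $|x-y|>1/\tau$ together contribute at most $Cn\tau$ to $I$. With all integration variables in $Q$, we get
$$I\le Cn\tau+\iint_{|x-y|\le1/\tau}E|\Theta_{x,y}H(\zeta)|\,dx\,dy.$$

Put $b(y,z)=|H(\zeta+y)-H(\zeta+z)|$, which is at most $2|y-z|$. By Corollary 6,
$$
\iint_{|y-z|\le2/\tau}Eb\le Cn\tau^{-d-3}R^{-1/8},\qquad
\iint_{|y-z|\le2/\tau}Eb^2\le Cn\tau^{-d-4}R^{-1/8}.\tag{14}
$$
Since $R^{-1/8}=\tau^{4d^2}$, the first bracket in (9) contributes at most $Cn\tau$.

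For the second bracket, put $\gamma=\tau^{d+1}$. For $z\in Q\cap\mathbb B(x,\gamma)$,
$$|H(\zeta+x+y)-H(\zeta)|\le2\gamma+|H(\zeta+x+y)-H(\zeta+x+z)|.$$
Average over $z$, and use (F4) to absorb the point $x$ into $\zeta$. The second bracket then contributes at most
$$Cn\gamma\tau^{-d}+C\gamma^{-d}\iint_{|y-z|\le2/\tau}E\big[\,|\zeta\cap\mathbb B(z,\gamma)|\;b(y,z)\big]\,dy\,dz.$$
By Cauchy–Schwarz and (14), this is at most
$$Cn\tau+Cn\gamma^{-d}\tau^{-d-2}R^{-1/16}=Cn\tau+Cn\tau^{d^2-2d-2}\le Cn\tau.$$
Thus $I\le Cn\tau$, and (13) gives
$$\operatorname{Var}Z(\Pi)\le Cn\tau^{1/3}.\tag{15}$$

### A fixed number of points

For $1\le j\le m$, the law of $\mathcal X_{m-j}+\Pi_{j/n}$ has density at most $C\sqrt{m/j}$ with respect to the law of $\Pi_{m/n}$. Indeed, on configurations of size $k$ the density is
$$P(\operatorname{Poi}(j)=k-m+j)\big/P(\operatorname{Poi}(m)=k).$$
Comparing consecutive $k$ shows that this is largest at $k=m$, where Stirling's formula gives the bound.

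Let $e_j=\sup_{f\in\mathcal L}\|f(\mathcal X_j)-Ef(\Pi_{j/n})\|_2$. Conditioning on the first $m-j$ points gives $\|f(\mathcal X_m)-f_{j/n}(\mathcal X_{m-j})\|_2\le e_j$. By Jensen's inequality and the density bound,
$$\|f(\mathcal X_m)-Ef(\Pi_{m/n})\|_2\le e_j+C(m/j)^{1/4}\operatorname{sd}f(\Pi_{m/n}).\tag{16}$$

Take $j=\lfloor m/2\rfloor$ and use (12). This gives $e_m\le e_{\lfloor m/2\rfloor}+CLm^{1/2-1/d}$ for $m\ge2$. Since $e_1\le CL$ and $d\ge3$, summing a geometric series yields $e_m\le CLm^{1/2-1/d}$.

Now apply (16) with $f=Z$, $m=n$ and $j=\lceil\tau^{1/3}n\rceil$. By (15),
$$\operatorname{sd}Z(\mathcal X_n)\le C\sqrt n\,(\tau^{1/18}+\tau^{1/12}).$$
Since $\tau\le(\log n)^{-1/(288d^4)}$, Theorem 2 follows with $\alpha=1/(5184d^4)$. ∎

## 6. Proof of Theorem 1

Put $\varepsilon_n=(\log n)^{-\alpha}$ and $\sigma_n=n^{-1/2}\operatorname{sd}F(\mathcal X_n)$. By (2), it suffices to treat $F(\mathcal X_n)$.

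### Step 1: $\sigma_n\ge c$

Fix an open unit cube in $Q$, a configuration $\omega$ outside it, and an even integer $j$. Placing $j^d$ coincident points in the cube leaves $F(\omega)$ unchanged.

Instead, place the set $\chi$ of centres of the $j^d$ equal subcubes. In an optimal matching for $\omega+\chi$, the edges incident to $\chi$ have length at least $j^{d-1}/2$ inside the cube. Delete those portions. This leaves an even number, at most $j^d$, of loose ends on the surface of the cube. Pair them by applying (F1) on each face. By (F2),
$$F(\omega+\chi)-F(\omega)\ge\tfrac12j^{d-1}-Cj^{d(d-2)/(d-1)}.$$
Fix $j=j(d)$ so that the right side is at least 1.

Take $\lfloor L\rfloor^d$ disjoint unit cubes in $Q$, and condition on which cube, if any, contains each point. The contents of the cubes are then independent. So the conditional variance of $F$ is at least the sum, over cubes, of the variance of its conditional mean given the contents of that cube.

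For a cube with exactly $j^d$ points, this conditional mean is 1-Lipschitz in each point and has oscillation at least 1. Its variance is therefore at least $c$. The expected number of such cubes is at least $cn$. Hence $\sigma_n\ge c$.

### Step 2: an approximately linear decomposition

Put $\lambda=\ell^d$, so $\lambda\le n^{1/30}$. For one block $b$, let $Y=m_{\partial b}(\Pi\cap b)$ and $\nu=|\Pi\cap b|$. By (1), $0\le Y\le\ell\nu$, and
$$\varphi(k):=E[Y\mid\nu=k+1]-E[Y\mid\nu=k]$$
satisfies $|\varphi|\le\ell$. Define
$$\beta=E\varphi(\nu)=\frac{\operatorname{Cov}(Y,\nu)}{\lambda},\qquad s(\ell)^2=\frac{\operatorname{Var}(Y-\beta\nu)}{\lambda}.$$

Couple the samples so that $\Pi=\mathcal X_N$, and put $T=S(\Pi)-\beta N$. Then $T$ is a sum of $n/\lambda$ independent copies of $Y-\beta\nu$, and $\operatorname{Var}T=ns(\ell)^2$.

Condition on $N$, put $D=|N-n|$, and consider
$$S(\mathcal X_N)-S(\mathcal X_n)-\beta(N-n).\tag{17}$$
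Resampling one of the $D$ extra points changes (17) by at most $2\ell$. Resampling a common point changes it by at most $4\ell$, and only if the old or new block of that point contains an extra point. That event has probability at most $2D\lambda/n$. By the Efron–Stein inequality, the conditional variance of (17) is at most $C\ell^2\lambda D$.

Next, $ES(\mathcal X_{i+1})-ES(\mathcal X_i)=E\varphi(\operatorname{Bin}(i,\lambda/n))$. The total variation distance from $\operatorname{Bin}(i,\lambda/n)$ to $\operatorname{Poi}(\lambda)$ is at most $(|i-n|+1)\lambda/n$. So the conditional mean of (17) is at most $2\ell\lambda D(D+1)/n$ in absolute value.

Thus (17) has $L^2$ norm at most $Cn^{1/3}$. By Theorem 2, for every admissible $\ell$,
$$\operatorname{sd}\big(F(\mathcal X_n)-T\big)\le C\sqrt n\,\varepsilon_n,\qquad|\sigma_n-s(\ell)|\le C\varepsilon_n.\tag{18}$$
In particular, $s(\ell)\ge c$.

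### Step 3: zero-bias contraction

For $W$ of mean zero and variance one, the zero-bias transform $W^*$ is defined by $E[Wf(W)]=Ef'(W^*)$. Lemmas 2.1 and 2.2 of [G] state that the normalized sum $\overline W$ of $k$ independent copies of $W$ satisfies
$$d_W(\overline W,\mathcal N)\le2\,d_W(\overline W,\overline W^{\,*})\le2k^{-1/2}\,d_W(W,W^*).$$
Also $d_W(W,W^*)\le E|W|+E|W^*|\le1+\frac12E|W|^3$.

Apply this with $W$ the standardization of $Y-\beta\nu$ and $k=n/\lambda$. Since $|Y-\beta\nu|\le2\ell\nu$ and $s(\ell)\ge c$, we have $E|W|^3\le C\ell^3\lambda^{3/2}$. The standardization of $T$ is therefore within $C\lambda^3n^{-1/2}\le Cn^{-2/5}$ of $\mathcal N$.

By (18) and Step 1, the standardizations of $F(\mathcal X_n)$ and $T$ differ by at most $C\varepsilon_n$ in $L^2$. This proves the normal approximation.

### Step 4: convergence of the variance

Put $Y_0=Y/\ell$. Its conditional law given $\nu$ does not depend on $\ell$, and $0\le Y_0\le\nu$. We have
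$$s(\ell)^2=\ell^{2-d}\big(\operatorname{Var}Y_0-\operatorname{Cov}(Y_0,\nu)^2/\lambda\big).$$
By the formula $\frac d{d\lambda}Eg(\nu)=E[g(\nu+1)-g(\nu)]$, the bracket and its $\lambda$-derivative are $O(\lambda^3)$. Hence $|(s^2)'(\ell)|\le C\ell^{3d+1}$ for $\ell\ge1$.

Let $n\le n'\le n^2$. Put $L'=(n')^{1/d}$ and $\ell_0=L^{1/(15d)}$. The lengths
$$\ell=L/\lceil L/\ell_0\rceil,\qquad\ell'=L'/\lceil L'/\ell_0\rceil$$
are admissible for $n$ and $n'$ respectively, and they differ by at most $\ell_0^2/L$. Therefore
$$|s(\ell)^2-s(\ell')^2|\le C\ell_0^{3d+3}/L\le CL^{-1/2}.$$
By (18), $|\sigma_n-\sigma_{n'}|\le C\varepsilon_n$.

These errors decrease geometrically along $n,n^2,n^4,\dots$. So $\sigma_n$ converges to some $\sigma$, with $|\sigma_n-\sigma|\le C\varepsilon_n$. By Step 1, $\sigma>0$.

For a Poisson number of points, take $T=S(\Pi)$ and replace $s(\ell)^2$ by $\operatorname{Var}Y/\lambda$, which is at least $s(\ell)^2\ge c$. The analogue of (18) is the Poisson part of Theorem 2, and Steps 3 and 4 apply with $\beta=0$. ∎
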